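# Critical regularity for an elastic membrane immersed in a Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Peskin's immersed boundary problem for the full Navier–Stokes equations in a bounded domain of $\mathbb R^3$ or $\mathbb R^2$, with a general hyperelastic membrane and two arbitrary viscosities. With both the velocity and the membrane at scaling-critical regularity, we prove local well-posedness for large data and exponential stability of normally stable equilibria, including the Hookean spheres. The main tool is a maximal $L^1$-regularity estimate for the two-phase Stokes system with a moving interface of critical regularity.

## 1. Introduction

This paper deals with the *immersed boundary problem* of C. S. Peskin [17], set in a smooth bounded domain $\Omega\subset\mathbb R^d$ with connected boundary, $d\in\{2,3\}$:

$$
\left\{\begin{aligned}
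&\partial_tU+U\cdot\nabla U-\operatorname{div}(2\mu D(U))+\nabla P=\int_\Sigma \mathfrak F(X)(y)\,\delta_{X(t,y)}\,d\sigma(y)&&\text{in }\Omega,\\
&\operatorname{div}U=0\ \text{ in }\Omega,\qquad U=0\ \text{ on }\partial\Omega,\\
&\partial_tX=U(t,X)&&\text{on }\Sigma,\\
&(U,X)|_{t=0}=(U_0,X_0).
\end{aligned}\right.\tag{1.1}
$$

Here $\Sigma$ is a closed connected smooth manifold of dimension $d-1$, the membrane is an embedding $X(t):\Sigma\to\Omega$, and $D(U)$ is the symmetric gradient. The viscosity $\mu$ equals $\mu_+>0$ inside the membrane and $\mu_->0$ outside. The force $\mathfrak F(X)=-\mathcal W'(X)$ derives from an elastic energy

$$\mathcal W(X)=\int_\Sigma W(y,dX(y))\,d\sigma(y),$$

with $W$ smooth. We call $X$ *elliptic* if the Legendre–Hadamard condition holds:

$$\partial^2_{\xi}W(y,dX(y))[\zeta\otimes\eta,\zeta\otimes\eta]>0\qquad (y\in\Sigma,\ 0\ne\zeta\in\mathbb R^d,\ 0\neq\eta\in T_y^*\Sigma).\tag{1.2}$$

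For Peskin's Hookean law $W=\frac12|dX|^2$, every embedding is elliptic.

Most of the existing theory neglects inertia. For the planar Stokes problem, local well-posedness and the stability of circles are due to F.-H. Lin and J. Tong [14] and to Y. Mori, A. Rodenberg and D. Spirn [16]. Critical spaces were reached in [10] (small data, two viscosities), [5] and [3]. The three-dimensional Stokes problem was solved locally in Hölder spaces by E. García-Juárez, P.-C. Kuo, Y. Mori and R. Strain [9]; see [4] for critical spaces. The closest work with inertia is that of J. Tong and D. Wei [21], who treat a string in the whole plane, with one viscosity and subcritical velocities. We are not aware of any well-posedness theorem for (1.1) in dimension three, at any level of regularity.

Our aim is to solve (1.1) with norms invariant under

$$(U_0(x),X_0(y))\leadsto(kU_0(kx),\,k^{-1}X_0(ky)),\qquad k>0.\tag{1.3}$$

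With time rescaled by $k^2$, this change preserves the system up to a dilation of the geometry and a factor in front of $W$. We prove:

- local well-posedness for arbitrary critical data with an elliptic membrane;
- global well-posedness and exponential convergence near stable equilibria.

The method comes from the work of R. Danchin and P. Tolksdorf [8] on compressible flows; see also [7]. They obtain an $L^1$-in-time Lipschitz bound in a domain by applying the Da Prato–Grisvard theorem [6] in a real interpolation space with second index $1$. They then solve the nonlinear problem by contraction on a fixed configuration, freezing coefficients for large data.

Two obstacles are specific to (1.1). First, the fluid smooths at order two and the membrane at order one, so a single interpolation parameter does not lead to the critical space for both. We subtract the stationary velocity generated by the membrane, a device familiar from D. Hoff's work on compressible flows [11], and use the endpoint theorem twice. Second, the transmission condition moves with the membrane, so the domain of the Stokes operator depends on time. We combine the endpoint estimate with the parametrix of Kato and Tanabe [13] and with holomorphic dependence on the coefficients. This avoids any $L^1$ theory for inhomogeneous interface data.

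To state the results, fix

$$d-1<p<d,\qquad s:=\frac dp-1\in\Bigl(0,\frac1p\Bigr),\qquad B^\sigma:=B^\sigma_{p,1},\qquad Y^j:=B^{1+j+\frac{d-1}p}(\Sigma),\qquad Y:=Y^0.$$

The spaces $B^s(\Omega)$ and $Y$ are critical for (1.3). Let $\mathcal X$ be the space of divergence-free fields in $B^s(\Omega)$ that are tangent to $\partial\Omega$.

A map $\Phi\in B^{s+2}(\Omega;\mathbb R^d)$ is *admissible* if it is a $C^1$ diffeomorphism of $\overline\Omega$ equal to the identity near $\partial\Omega$. Given an embedding $X_0\in Y$, Lemma A.1 identifies $\Sigma$ with a smooth hypersurface in $\Omega$ and provides an admissible $\Phi_0$ with $\Phi_0|_\Sigma=X_0$. From now on $d\sigma$ is the surface measure, its density being absorbed in $W$. Let $\Omega_+$ and $\Omega_-$ be the inner and outer components of $\Omega^\sharp:=\Omega\setminus\Sigma$, let $n$ be the outer normal of $\Omega_+$, and put

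$$Z:=B^{s+2}(\Omega^\sharp)\cap H^1_0(\Omega)\hookrightarrow W^{1,\infty}(\Omega).$$

Fix an extension operator $E$, bounded from $Y$ to $B^{s+2}(\Omega)$ and from $Y^{-1}$ to $B^{s+1}(\Omega)$, with values supported in a fixed compact subset of $\Omega$. Set $\Phi(X):=\Phi_0+E(X-X_0)$. To a map $\Phi$ we associate

$$F:=D\Phi,\qquad J:=\det F,\qquad a:=F^{-1},\qquad m:=Ja,$$

$$\tau_\Phi(u):=\mu\bigl(Du\,a+(Du\,a)^T\bigr),\qquad \mathfrak a_\Phi(u,\varphi):=\int_\Omega\tau_\Phi(u):(D\varphi\,m)\,dy,$$

where $\mu=\mu_\pm$ on $\Omega_\pm$. Piola's identity gives $\operatorname{div}(mu)=\operatorname{tr}(Du\,m)$. With $\Phi=\Phi(X)$ and $u:=U\circ\Phi$, System (1.1) becomes

$$
\left\{\begin{aligned}
&\int_\Omega J\bigl(\partial_tu+Du\,a\,(u-\partial_t\Phi)\bigr)\cdot\varphi\,dy+\mathfrak a_\Phi(u,\varphi)+\mathcal W'(X)\varphi|_\Sigma=0,\\
&\operatorname{div}(mu)=0,\qquad\partial_tX=u|_\Sigma,
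\end{aligned}\right.\tag{1.4}
$$

for a.e. $t$ and all $\varphi\in H^1_0(\Omega)$ with $\operatorname{div}(m\varphi)=0$. A *solution* on $[0,T]$ is a pair satisfying (1.4), with $\Phi(X(t))$ admissible for all $t$, that belongs to $\mathbb E(T):=\mathbb E_u(T)\times\mathbb E_X(T)$, where

$$\mathbb E_u(T):=W^{1,1}(0,T;B^s)\cap L^1(0,T;Z),\qquad \mathbb E_X(T):=W^{1,1}(0,T;Y)\cap L^1(0,T;Y^1).$$

The norms of these spaces include the supremum in time of the $B^s$ and $Y$ norms, respectively.

**Theorem 1.1.** *Let $U_0\in\mathcal X$ and let $X_0\in Y$ be an elliptic embedding of $\Sigma$ into $\Omega$. There is $T>0$ such that (1.4) has a unique solution in $\mathbb E(T)$ with data $(U_0\circ\Phi_0,X_0)$. The same $T$ works for nearby data, and the map $(mu,X)|_{t=0}\mapsto(u,X)$ is $C^\infty$ from a neighbourhood in $\mathcal X\times Y$ to $\mathbb E(T)$.*

The underlying linear estimate is the following.

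**Theorem 1.2.** *Let $\Phi_0$ be admissible. There are $r_0,C>0$ with the following property. Let $T\le1$, and let $\Phi$ be a real path with*

$$\|\Phi(0)-\Phi_0\|_{B^{s+2}}+\|\partial_t\Phi\|_{L^1(0,T;B^{s+2})}<r_0.\tag{1.5}$$

*If $f\in L^1(0,T;B^s)$ and $m(0)w_0\in\mathcal X$, there is a unique $w\in\mathbb E_u(T)$ with $w(0)=w_0$, $\operatorname{div}(mw)=0$ and*

$$\int_\Omega J\,\partial_tw\cdot\varphi\,dy+\mathfrak a_\Phi(w,\varphi)=\int_\Omega Jf\cdot\varphi\,dy$$

*for all $\varphi$ as in (1.4). Moreover, $\|w\|_{\mathbb E_u(T)}\le C\bigl(\|w_0\|_{B^s}+\|f\|_{L^1(0,T;B^s)}\bigr)$.*

Let $\operatorname{Vol}(X)$ be the volume enclosed by the membrane. An *equilibrium* is an embedding $X_*$ with $\mathcal W'(X_*)=\Pi\operatorname{Vol}'(X_*)$ for some constant $\Pi$. Put

$$Q:=(\mathcal W-\Pi\operatorname{Vol})''(X_*),\qquad \ell:=\operatorname{Vol}'(X_*),\qquad\mathcal K:=\{\xi\in H^1(\Sigma): Q(\xi,\cdot)=0\text{ on }\ker\ell\}.$$

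A smooth elliptic equilibrium is *normally stable* if

1. $Q\ge0$ on $\ker\ell$, and $\ell\not\equiv0$ on $\mathcal K$;
2. $X_*$ lies on a smooth finite-dimensional manifold of smooth equilibria whose tangent space at $X_*$ is $\mathcal K$.

**Theorem 1.3.** *Let $X_*$ be normally stable. Identify $\Sigma$ with $X_*(\Sigma)$ and use $\Phi(X)=\mathrm{id}+E(X-X_*)$. If*

$$\alpha:=\|U_0\|_{B^s}+\|X_0-X_*\|_Y$$

*is small enough and $U_0\in\mathcal X$, then the solution is global. There are an equilibrium $X_\infty$ and constants $c,C>0$, independent of the data, such that $\|X_\infty-X_*\|_Y\le C\alpha$ and*

$$\|u(t)\|_{B^s}+\|X(t)-X_\infty\|_Y+\int_t^\infty\bigl(\|u\|_Z+\|X-X_\infty\|_{Y^1}\bigr)\,dt'\le C\alpha e^{-ct}.$$

*For the Hookean law on $\Sigma=\mathbb S^{d-1}$, this applies to all uniformly parametrized circles ($d=2$) and all conformally parametrized round spheres ($d=3$) in $\Omega$.*

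In dimension two, some of the works quoted above allow strings outside $Y$. The gain in that case lies in the critical velocity, the walls, and the viscosity contrast for large data.

Section 2 collects known results. Sections 3 and 4 contain the linear study, first for the fluid and then for the membrane. Theorems 1.1 and 1.3 are proved in Sections 5 and 6. Two geometric facts are left to the Appendix.

## 2. Some background

### 2.1. Function spaces and the endpoint theorem

We use the following standard facts; see [22] and [8, Section 5].

- $B^s(\Omega^\sharp)=B^s(\Omega)\hookrightarrow L^2$. The embeddings $H^1(\Omega)\hookrightarrow B^s(\Omega)$ and $Y^1\hookrightarrow H^2(\Sigma)$ are compact.
- Composition with a $C^1$ diffeomorphism is bounded on $L^p$ and $B^s$. So is the Helmholtz projector, which also preserves $C^\infty(\overline\Omega)$. In particular, smooth fields are dense in $\mathcal X$.
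- $B^{s+1}(\Omega)\hookrightarrow C(\overline\Omega)\cap W^{1,d}(\Omega)$ is an algebra. It acts by multiplication on $B^s$, $B^{s+1}(\Omega^\sharp)$ and $W^{1,p}(\Omega^\sharp)$. Its trace space $Y^{-1}\hookrightarrow H^{1/2}(\Sigma)$ is also an algebra. Smooth functions induce smooth superposition operators on both algebras.
- For $0<\sigma<1/p$,
$$(L^p,W^{2,p}(\Omega^\sharp))_{\sigma/2,1}=(L^p,W^{2,p}_0(\Omega^\sharp))_{\sigma/2,1}=B^\sigma(\Omega).\tag{2.1}$$

Let $\psi_{y,\delta}=\psi((\cdot-y)/\delta)$, where $\psi$ is a smooth cutoff equal to $1$ on the unit ball. By [8, Appendix B],

$$\lim_{\delta\to0}\|\psi_{y,\delta}\,(c-c(y))\|_{B^{s+1}}=0\qquad(c\in B^{s+1}(\Omega),\ y\in\overline\Omega).\tag{2.2}$$

Taking traces gives the same property in $Y^{-1}$.

We also use that a locally bounded Banach-valued map is holomorphic as soon as it is holomorphic against a separating family of functionals [2].

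**Theorem 2.1** (Da Prato–Grisvard [6]; see [8, Section 2]). *Let $-A$ generate an analytic semigroup on a Banach space $\mathcal Y$, and let $\mathcal Y_\theta:=(\mathcal Y,D(A))_{\theta,1}$ with $0<\theta<1$. For $T\le1$, the solution of $x'+Ax=f$ satisfies*

$$\|x'\|_{L^1(0,T;\mathcal Y_\theta)}+\|Ax\|_{L^1(0,T;\mathcal Y_\theta)}\le C\bigl(\|x(0)\|_{\mathcal Y_\theta}+\|f\|_{L^1(0,T;\mathcal Y_\theta)}\bigr).$$

### 2.2. The Stokes system with a smooth interface

Write $[f]=f_+-f_-$ for the jump across $\Sigma$. For $\mathbf u=(u,q)$, define

$$\mathcal S_\Phi(\lambda)\mathbf u:=\Bigl(\lambda u-J^{-1}\operatorname{div}(\tau_\Phi(u)m^T)+a^T\nabla q,\ \ \operatorname{div}(mu),\ \ J^{-1}F^T[\tau_\Phi(u)m^T]n-[q]n\Bigr).$$

This is the two-phase Stokes operator on $\Phi(\Omega)$, pulled back by $\Phi$. The stress jump has been multiplied by $J^{-1}F^T$, so that the coefficient of $[q]$ does not depend on $\Phi$.

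The pressure $q$ and the second component of the data are normalized to have mean zero. We use two pairs of spaces:

$$\mathcal E_0=\bigl(W^{1,p}_0(\Omega)\cap W^{2,p}(\Omega^\sharp)\bigr)\times W^{1,p}(\Omega^\sharp),\qquad\mathcal F_0=L^p\times W^{1,p}(\Omega^\sharp)\times W^{1-1/p,p}(\Sigma),$$

$$\mathcal E_s=Z\times B^{s+1}(\Omega^\sharp),\qquad\mathcal F_s=B^s\times B^{s+1}(\Omega^\sharp)\times Y^{-1}.$$

With $\|\cdot\|_*$ the norm of the dual of $W^{1,p'}(\Omega)$, put

$$\|\mathbf u\|_\lambda:=\|\mathbf u\|_{\mathcal E_0}+|\lambda|\|u\|_{L^p},\qquad |(f,g,h)|_\lambda:=\|(f,g,h)\|_{\mathcal F_0}+|\lambda|\|g\|_*+|\lambda|^{\frac12-\frac1{2p}}\|h\|_{L^p(\Sigma)}.$$

By interpolation, the latter also controls $|\lambda|^{1/2}\|g\|_{L^p}$.

**Proposition 2.2** (known results). *Let $\Phi$ be a smooth orientation-preserving embedding of $\overline\Omega$ in $\mathbb R^d$.*

(a) *There are $\lambda_0,C>0$ such that, for $|\arg\lambda|\le3\pi/4$ and $|\lambda|\ge\lambda_0$, the map $\mathcal S_\Phi(\lambda):\mathcal E_0\to\mathcal F_0$ is bijective and $\|\mathbf u\|_\lambda\le C|\mathcal S_\Phi(\lambda)\mathbf u|_\lambda$.*

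(b) *The map $\mathcal S_\Phi(0):\mathcal E_s\to\mathcal F_s$ is an isomorphism.*

(c) *The map $N_\Phi:k\mapsto v|_\Sigma$, where $\mathcal S_\Phi(0)(v,q)=(0,0,J^{-1}F^Tk)$, is a classical pseudodifferential operator of order $-1$ with symmetric positive definite principal symbol.*

Part (a) is in [20] and [15]. Part (b) follows by interpolation from the $W^{2,p}$ and $W^{3,p}$ theory of elliptic transmission problems [1, 18]. For (c), see [12]. In physical variables the symbol is, up to a positive area factor,

$$\frac1{(\mu_++\mu_-)|\eta|}\Bigl(I+\frac{\eta\otimes\eta}{|\eta|^2}+n\otimes n\Bigr)^{-1}.$$

Finally, for any $C^1$ embedding $\Phi$, Korn's inequality and the inf-sup condition on $\Phi(\Omega)$ show that the weak problem

$$\mathfrak a_\Phi(v,\varphi)-\int_\Omega q\operatorname{div}(m\varphi)\,dy=\langle f,\varphi\rangle\quad(\varphi\in H^1_0),\qquad\operatorname{div}(mv)=g\tag{2.3}$$

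has a unique solution, with $\|v\|_{H^1}+\|q\|_{L^2}\lesssim\|f\|_{H^{-1}}+\|g\|_{L^2}$. This persists under small complex perturbations of $D\Phi$ in $L^\infty$.

## 3. Study of the two-phase Stokes operator

### 3.1. Interfaces of critical regularity

**Proposition 3.1.** *Let $\Phi_0$ be admissible. There is a ball $\mathcal O\subset B^{s+2}(\Omega;\mathbb C^d)$ centred at $\Phi_0$ on which (a) and (b) of Proposition 2.2 hold with uniform constants. The inverses depend holomorphically on $\Phi\in\mathcal O$.*

*Proof.* **First step: perturbations and commutators.** The coefficients of $\mathcal S_\Phi$ are holomorphic functions of $\Phi$ with values in $B^{s+1}$. If those of $\Phi$ and $\Phi'$ differ by at most $\varepsilon$ in that space, the multiplier properties give

$$|(\mathcal S_\Phi-\mathcal S_{\Phi'})\mathbf u|_\lambda\lesssim\varepsilon\|\mathbf u\|_\lambda,\qquad\|(\mathcal S_\Phi-\mathcal S_{\Phi'})\mathbf u\|_{\mathcal F_s}\lesssim\varepsilon\|\mathbf u\|_{\mathcal E_s}.\tag{3.1}$$

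For the first inequality, we use $\|\operatorname{div}((m-m')u)\|_*\lesssim\varepsilon\|u\|_{L^p}$ and the absence of $q$ from the difference of the third components. Hence (a) and (b), as well as the corresponding a priori estimates, are open conditions on $\Phi$.

For smooth $\chi$ and $|\lambda|\ge1$, Leibniz' rule yields

$$|[\mathcal S_\Phi(\lambda),\chi]\mathbf u|_\lambda\le C_\chi\bigl(|\lambda|^{-1/2}\|\mathbf u\|_\lambda+\|q\|_{L^p}+|\lambda|\|mu\|_*\bigr),\tag{3.2}$$

$$\|[\mathcal S_\Phi(0),\chi]\mathbf u\|_{\mathcal F_s}\le C_\chi\bigl(\|u\|_{B^{s+1}(\Omega^\sharp)}+\|q\|_{B^s}\bigr).\tag{3.3}$$

**Second step: freezing the coefficients.** Let $\Phi$ be admissible and $y\in\overline\Omega$. Proposition 2.2 applies to the linear map $M=D\Phi(y)$. By (2.2), Inequalities (3.1) hold for the pair $(\Phi,M)$ with arbitrarily small $\varepsilon$, provided $\mathbf u$ is supported in a small enough ball around $y$. On such a ball, the difference is absorbed by the estimates for $\mathcal S_M$.

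Cover $\overline\Omega$ by finitely many of these balls, apply this to $\chi_k\mathbf u$ for a subordinate partition of unity, and sum. Renormalizing the mean of $\chi_kq$ costs only $\|q\|_{L^p}$. For large $|\lambda|$ in the sector, we obtain

$$\|\mathbf u\|_\lambda\lesssim|\mathcal S_\Phi(\lambda)\mathbf u|_\lambda+\|q\|_{L^p}+|\lambda|\|mu\|_*,\tag{3.4}$$

and likewise

$$\|\mathbf u\|_{\mathcal E_s}\lesssim\|\mathcal S_\Phi(0)\mathbf u\|_{\mathcal F_s}+\|u\|_{B^{s+1}(\Omega^\sharp)}+\|q\|_{B^s}.\tag{3.5}$$

**Third step: removing the lower order terms.** By compactness,

$$\|u\|_{B^{s+1}(\Omega^\sharp)}+\|q\|_{B^s}\le\varepsilon\|\mathbf u\|_{\mathcal E_s}+C_\varepsilon(\|u\|_{H^1}+\|q\|_{L^2}).\tag{3.6}$$

Together with (2.3), this removes the last two terms of (3.5).

Suppose that the estimate in (a) fails. Then there are $|\lambda_j|\to\infty$ in the sector and $\mathbf u_j$ with

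$$\|\mathbf u_j\|_{\lambda_j}=1,\qquad|\mathcal S_\Phi(\lambda_j)\mathbf u_j|_{\lambda_j}\to0.$$

Along a subsequence, $\lambda_ju_j\rightharpoonup\bar u$ in $L^p$, $q_j\rightharpoonup\bar q$ in $W^{1,p}(\Omega^\sharp)$, and $u_j\rightharpoonup0$ in $W^{2,p}(\Omega^\sharp)$. The three components of $\mathcal S_\Phi$ give in the limit

$$\bar u+a^T\nabla\bar q=0\ \text{ in }\Omega^\sharp,\qquad\int_\Omega m\bar u\cdot\nabla\phi\,dy=0\quad(\phi\in W^{1,p'}(\Omega)),\qquad[\bar q]=0.$$

Thus $\bar u\circ\Phi^{-1}$ is both a gradient and a solenoidal field tangent to $\partial\Omega$. It follows that $\bar u=0$ and $\bar q=0$. By compact embedding, the last two terms of (3.4) tend to zero, which is a contradiction.

**Last step: existence.** Join $\Phi_0$ by a segment to a smooth admissible map that is $C^1$-close to it. All points of the segment are admissible. By openness and compactness, the a priori estimates are uniform along it. The method of continuity and Proposition 2.2 give (a) and (b) at $\Phi_0$. A Neumann series based on (3.1) completes the proof. ∎

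### 3.2. The endpoint estimate

Let $L^p_\Phi:=m^{-1}L^p_\sigma(\Omega)$, where $L^p_\sigma$ is the usual solenoidal space. Consider the map

$$(z,\nabla\pi)\mapsto m^{-1}z+a^T\nabla\pi,\qquad z\in L^p_\sigma,\ \pi\in W^{1,p}(\Omega).$$

For $\Phi=\Phi_0$, it is the pulled-back Helmholtz decomposition. It is therefore an isomorphism onto $L^p$, and also at the level of $B^s$. Shrinking $\mathcal O$, we obtain projections $P_\Phi$ onto $L^p_\Phi$ that are bounded on both spaces and holomorphic in $\Phi\in\mathcal O$.

For $f\in L^p_\Phi$, let $R(\lambda)f$ be the velocity component of $\mathcal S_\Phi(\lambda)^{-1}(f,0,0)$. This family satisfies the resolvent identity. It is injective, since $R(\lambda)f=0$ forces $f=a^T\nabla q$ with $[q]=0$. Hence it is the resolvent of a closed operator $-A_\Phi$.

With $\omega:=2\lambda_0$, the operator $\hat A:=A_\Phi+\omega$ is invertible and sectorial of angle less than $\pi/2$, uniformly in $\Phi$. It is densely defined by reflexivity. Its graph norm is equivalent to the norm of $W^{2,p}(\Omega^\sharp)$. By (b) and uniqueness for (2.3),

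$$w\in D(A_\Phi),\ \hat Aw\in B^s\quad\Longrightarrow\quad w\in Z,\quad \|w\|_Z\lesssim\|\hat Aw\|_{B^s}.\tag{3.7}$$

To work on a space independent of $\Phi$, set $L_\Phi:=m\hat Am^{-1}$. For $x\in\mathcal X$, define

$$H_\Phi(t)x:=\bigl(L_\Phi e^{-tL_\Phi}x,\ m^{-1}e^{-tL_\Phi}x\bigr),\qquad\varepsilon_x(T):=\sup_{\Phi\in\mathcal O}\int_0^T\|H_\Phi(t)x\|_{\mathcal X\times Z}\,dt.$$

**Proposition 3.2.** *We have $\varepsilon_x(\infty)\lesssim\|x\|_{B^s}$, and $\varepsilon_x(T)\to0$ as $T\to0$. Moreover, $\|e^{-tL_\Phi}x-x\|_{B^s}\le\varepsilon_x(t)$. The maps $\Phi\mapsto e^{-tL_\Phi}x$ and $\Phi\mapsto H_\Phi(t)x$ are holomorphic for $t>0$.*

*Proof.* Let $K$ and $K_0$ be the $K$-functionals of the couples $(L^p_\Phi,D(\hat A))$ and $(L^p,W^{2,p}_0(\Omega^\sharp))$. We claim that

$$K(t,w)\lesssim K_0(t,w)\qquad(w\in L^p_\Phi,\ t>0).\tag{3.8}$$

This is clear for $t\geq1/\lambda_0$. Otherwise, put $\lambda=1/t$ and $w_1=\lambda R(\lambda)w$, and take any $w_2\in W_0^{2,p}(\Omega^\sharp)$. With the pressure of $w_1$, the difference $w_1-w_2$ solves the resolvent problem with data

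$$\Bigl(\lambda(w-w_2)+J^{-1}\operatorname{div}(\tau_\Phi(w_2)m^T),\ -\operatorname{div}(mw_2),\ 0\Bigr).$$

Since $-\operatorname{div}(mw_2)=\operatorname{div}(m(w-w_2))$, estimate (a) gives

$$\|w-w_1\|_{L^p}+t\|w_1\|_{W^{2,p}(\Omega^\sharp)}\lesssim\|w-w_2\|_{L^p}+t\|w_2\|_{W^{2,p}(\Omega^\sharp)}.$$

This proves (3.8).

We now follow the Da Prato–Grisvard argument. Analyticity gives $\|\hat A^je^{-t\hat A}w\|_{L^p}\lesssim t^{-j}K(t,w)$ for $j=1,2$. By (2.1) and (3.8),

$$\|\hat Ae^{-t\hat A}w\|_{B^s}\lesssim\|\hat Ae^{-t\hat A}w\|_{L^p}^{1-s/2}\|\hat A^2e^{-t\hat A}w\|_{L^p}^{s/2}\lesssim t^{-1-s/2}K_0(t,w).$$

The integral of the right-hand side over $(0,\infty)$ is equivalent to $\|w\|_{B^s}$. Taking $w=m^{-1}x$ and using (3.7) proves the first assertion.

If $x$ is smooth, then $m^{-1}x$ is bounded in $B^\sigma$ for $s<\sigma<1/p$, uniformly in $\Phi$. Hence $\varepsilon_x(T)\lesssim T^{(\sigma-s)/2}$. The limit for general $x$ follows by density.

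The bound for $e^{-tL_\Phi}x-x$ follows by integrating in time. The Dunford integral gives holomorphy in $L^p$, and the uniform bounds upgrade it to the stated spaces. ∎

### 3.3. Moving interfaces

Let $\mathcal P_T$ be the ball of complex paths satisfying (1.5), with $r_0$ small compared with the radius of $\mathcal O$.

**Proposition 3.3.** *Let $T\le1$, $\Phi\in\mathcal P_T$, $x\in\mathcal X$ and $g\in L^1(0,T;\mathcal X)$. The problem*

$$\partial_tz+L_{\Phi(t)}z=g,\qquad z(0)=x\tag{3.9}$$

*has a solution, linear in $(x,g)$, such that $w:=m^{-1}z\in\mathbb E_u(T)$ and*

$$\|\partial_tz\|_{L^1(B^s)}+\|w\|_{L^1(Z)}\le C\bigl(\varepsilon_x(T)+\|g\|_{L^1(B^s)}\bigr).\tag{3.10}$$

*The map $\Phi\mapsto w\in\mathbb E_u(T)$ is holomorphic. For real $\Phi$, the solution is unique in this class.*

*Proof.* Apply Cauchy's formula to $\Phi\mapsto e^{-tL_\Phi}x-x$ and to $\Phi\mapsto H_\Phi(\cdot)x$. On the half ball of $\mathcal O$, it gives

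$$\sup_{t\le T}\|d_\Phi e^{-tL_\Phi}[\Psi]x\|_{B^s}+\int_0^T\|d_\Phi H_\Phi(t)[\Psi]x\|_{\mathcal X\times Z}\,dt\lesssim\varepsilon_x(T)\|\Psi\|_{B^{s+2}}.\tag{3.11}$$

Write $H_{\Phi(t')}(t)x=H_{\Phi(0)}(t)x+\int_0^{t'}d_\Phi H(t)[\partial_t\Phi]x$. Fubini's theorem and (3.11) yield

$$\int_0^T\sup_{0\le t'\le T}\|H_{\Phi(t')}(t)x\|_{\mathcal X\times Z}\,dt\lesssim\varepsilon_x(T).\tag{3.12}$$

We look for $z$ in the Kato–Tanabe form

$$z(t)=e^{-tL_{\Phi(t)}}x+\int_0^te^{-(t-t')L_{\Phi(t)}}\gamma(t')\,dt',\qquad\gamma\in L^1(0,T;\mathcal X).$$

Apply (3.12) to $x$ and to each $\gamma(t')$. This shows that $z(t)\in D(L_{\Phi(t)})$ for a.e. $t$, and

$$\|L_\Phi z\|_{L^1(B^s)}+\|m^{-1}z\|_{L^1(Z)}\lesssim\varepsilon_x(T)+\|\gamma\|_{L^1(B^s)}.$$

By (3.11) and (3.12), the function $t\mapsto e^{-(t-t')L_{\Phi(t)}}\gamma(t')$ is absolutely continuous on $[t',T]$. Its derivative has $L^1$ norm at most $C\|\gamma(t')\|_{B^s}$. Consequently $z\in W^{1,1}(0,T;\mathcal X)$, and

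$$\partial_tz+L_{\Phi(t)}z=\gamma+\mathcal R\gamma+d_\Phi e^{-tL_{\Phi(t)}}[\partial_t\Phi(t)]x,$$

where

$$\mathcal R\gamma(t):=\int_0^td_\Phi e^{-(t-t')L_{\Phi(t)}}[\partial_t\Phi(t)]\gamma(t')\,dt'.$$

By (3.11), the norm of $\mathcal R$ on $L^1(0,T;\mathcal X)$ is at most $Cr_0\le1/2$. The term containing $x$ has norm at most $C\varepsilon_x(T)$. We can therefore solve for $\gamma$, and (3.10) follows. Every term in the construction is holomorphic in $\Phi$.

For real $\Phi$, a solution with zero data satisfies

$$\int_\Omega J(\partial_tw+m^{-1}\partial_tm\,w+\omega w)\cdot w\,dy+\mathfrak a_\Phi(w,w)=0.$$

Since $\partial_tm$ and $\partial_tJ$ belong to $L^1(L^\infty)$, Gronwall's lemma gives $w=0$. ∎

Applying Cauchy's formula once more, we find on the half ball of $\mathcal P_T$, for fixed $(x,g)$,

$$
\begin{aligned}
\|d_\Phi w[\Psi]\|_{L^1(Z)}&\lesssim\bigl(\varepsilon_x(T)+\|g\|_{L^1(B^s)}\bigr)\|\Psi\|,\\
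\|d_\Phi w[\Psi]\|_{C(B^s)}&\lesssim\bigl(\|x\|_{B^s}+\|g\|_{L^1(B^s)}\bigr)\|\Psi\|,
\end{aligned}\tag{3.13}
$$

where $\|\Psi\|=\|\Psi(0)\|_{B^{s+2}}+\|\partial_t\Psi\|_{L^1(B^{s+2})}$.

*Proof of Theorem 1.2.* Suppose that $w\in Z$ satisfies $\operatorname{div}(mw)=0$, and let $k\in B^s$. By (b) and (2.3), the identity $\mathfrak a_\Phi(w,\varphi)=\int Jk\cdot\varphi$ for all test fields is equivalent to $w\in D(A_\Phi)$ and $A_\Phi w=P_\Phi k$. Thus the problem is (3.9) for $z=mw$, with

$$g=mP_\Phi\bigl(f+\omega w+m^{-1}\partial_tm\,w\bigr).\tag{3.14}$$

The terms containing $w$ are bounded by $C(1+\|\partial_t\Phi(t)\|_{B^{s+2}})\|w(t)\|_{B^s}$. Proposition 3.3, Picard iteration and Gronwall's lemma give the result. ∎

## 4. The linearized membrane equation

With $\nabla^2$ the Hessian on $\Sigma$, we have

$$\mathfrak F(X)=\mathsf C(y,dX)\nabla^2X+\mathsf c(y,dX).$$

Condition (1.2) says that the principal symbol of $-\mathsf C\nabla^2$ is symmetric positive definite. We call any tensor field with this property *elliptic*. For admissible $\Phi$ and elliptic $\mathsf C\in Y^{-1}$, Proposition 3.1 allows us to define

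$$\mathcal N:=-N_\Phi\mathsf C\nabla^2\in\mathcal L(Y^1,Y).$$

**Proposition 4.1.** *For $T\le1$, $\xi_0\in Y$ and $g\in L^1(0,T;Y)$, the equation $\partial_t\xi+\mathcal N\xi=g$ has a unique solution in $\mathbb E_X(T)$ with $\xi(0)=\xi_0$. It satisfies*

$$\|\xi\|_{\mathbb E_X(T)}\le C\bigl(\|\xi_0\|_Y+\|g\|_{L^1(0,T;Y)}\bigr),\tag{4.1}$$

*with $C$ independent of $T$.*

*Proof.* **First step: smooth coefficients.** Let $\Phi$ be any smooth embedding and let $\mathsf C$ be smooth. Then $\mathcal N$ is a classical pseudodifferential operator of order one. Its principal symbol $b$ is a product of two symmetric positive definite matrices, so it has positive eigenvalues.

For large $\lambda$ with $|\arg\lambda|\le3\pi/4$, the symbols $(|\lambda|+|\eta|)(\lambda+b)^{-1}$ are bounded in $S^0_{1,0}$. Quantizing $(\lambda+b)^{-1}$ gives a two-sided parametrix of $\lambda+\mathcal N$, with errors $O(|\lambda|^{-1})$ on every $B^\sigma(\Sigma)$. Hence $-\mathcal N$ generates an analytic semigroup on $B^\sigma(\Sigma)$, with domain $B^{\sigma+1}(\Sigma)$. Theorem 2.1, with $\mathcal Y=Y^{-1/2}$ and $\theta=1/2$, gives the proposition in this case.

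**Second step: commutators.** Say that a linear map $R$ on $Y^1$ is of *lower order* if, for every $\varepsilon>0$,

$$\|R\xi\|\le\varepsilon\|\xi\|_{Y^1}+C_\varepsilon\|\xi\|_Y.$$

Put $G:=J^{-1}F^T\mathsf C$ and $\mathcal U\xi:=\mathcal S_\Phi(0)^{-1}(0,0,G\nabla^2\xi)$. By (2.3),

$$\|\mathcal U\xi\|_{H^1\times L^2}\lesssim\|\xi\|_{H^2(\Sigma)}.$$

For smooth $\chi$, we have

$$\mathcal S_\Phi(0)\bigl(\chi\,\mathcal U\xi-\mathcal U(\chi\xi)\bigr)=[\mathcal S_\Phi(0),\chi]\,\mathcal U\xi+(0,0,G[\chi,\nabla^2]\xi).$$

By (3.3) and (3.6), it follows that $\chi\mathcal U-\mathcal U\chi$ is of lower order, with values in $\mathcal E_s$. In particular, so is $[\chi,\mathcal N]$, with values in $Y$.

**Third step: freezing the coefficients.** Fix $y\in\Sigma$. Let $M=D\Phi(y)$, and choose a smooth elliptic field $\mathsf C_y$ equal to $\mathsf C$ at $y$. Denote the corresponding objects by $G_y$, $\mathcal U_y$ and $\mathcal N_y$.

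Let $\chi$ be supported in $B(y,\delta)$, and put $\mathbf u:=\mathcal U_y(\chi\xi)$. Since $(1-\psi_{y,\delta})\chi=0$, the second step shows that $\xi\mapsto(1-\psi_{y,\delta})\mathbf u$ is of lower order. Now

$$\mathcal S_\Phi(0)\bigl(\mathbf u-\mathcal U(\chi\xi)\bigr)=(\mathcal S_\Phi(0)-\mathcal S_M(0))\mathbf u+\bigl(0,0,(G_y-G)\nabla^2(\chi\xi)\bigr).$$

Split $\mathbf u=\psi_{y,\delta}\mathbf u+(1-\psi_{y,\delta})\mathbf u$, and use (2.2), (3.1) and

$$\|\psi_{y,\delta}\mathbf u\|_{\mathcal E_s}\le\|\mathbf u\|_{\mathcal E_s}+\|(1-\psi_{y,\delta})\mathbf u\|_{\mathcal E_s}.$$

This gives

$$\|(\mathcal N-\mathcal N_y)(\chi\xi)\|_Y\le\varepsilon_y(\delta)\|\chi\xi\|_{Y^1}+\varepsilon\|\xi\|_{Y^1}+C_{\varepsilon,\chi}\|\xi\|_Y\tag{4.2}$$

for every $\varepsilon>0$, where $\varepsilon_y(\delta)\to0$ as $\delta\to0$, independently of $\chi$.

**Last step: conclusion.** For each $y$, choose $\delta$ so that the first term in (4.2) is absorbed by estimate (4.1) for $\mathcal N_y$. Take a finite subcover of $\Sigma$ and a subordinate partition of unity $(\chi_k)$. Then

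$$(\partial_t+\mathcal N_{y_k})(\chi_k\xi)=\chi_kg+(\mathcal N_{y_k}-\mathcal N)(\chi_k\xi)+[\mathcal N,\chi_k]\xi.$$

Summing the estimates and then choosing $\varepsilon$ small gives (4.1) with the additional term $C\|\xi\|_{L^1(0,T;Y)}$. Gronwall's lemma removes that term.

Estimate (4.1) is stable under small perturbations in $\mathcal L(Y^1,Y)$. Existence follows by the method of continuity along a segment from $(\Phi,\mathsf C)$ to nearby smooth coefficients. ∎

We next introduce the stationary velocity generated by the membrane. For $X$ near $X_0$ in $Y$, let $V(X)$ be the velocity solving (2.3) with $\Phi=\Phi(X)$, $g=0$ and $\langle f,\varphi\rangle=-\mathcal W'(X)\varphi|_\Sigma$.

**Lemma 4.2.** *The following properties hold on a neighbourhood of $X_0$ in $Y$.*

(i) *The map $V$ is smooth with values in $H^1_0(\Omega)$.*

(ii) *For $X\in Y^1$, we have $V(X)=V_2(X)X+V_0(X)$. Here $V_2$ and $V_0$ are smooth for the topology of $Y$, with values in $\mathcal L(Y^1,Z)$ and $Z$. The trace of $-V_2(X_0)$ is the operator $\mathcal N$ associated with $\Phi_0$ and $\mathsf C(\cdot,dX_0)$.*

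(iii) *For $w\in B^s$, define*

$$\mathcal G(w,X)\xi:=m^{-1}\bigl(dm(X)[\xi]\bigr)w-dV(X)[\xi].$$

*Then $\mathcal G$ is smooth with values in $\mathcal L(Y,B^s)$. For fixed $w_0\in B^s$ and every $\varepsilon>0$,*

$$\|\mathcal G(w_0,X_0)\xi\|_{B^s}\le\varepsilon\|\xi\|_Y+C_\varepsilon\|\xi\|_{Y^{-1}}.\tag{4.3}$$

*Proof.* Since $\partial_\xi W(\cdot,dX)\in Y^{-1}\hookrightarrow H^{1/2}(\Sigma)$, the functional $\mathcal W'(X)$ depends smoothly on $X$ in $H^{-1}(\Omega)$. This proves (i). Assertion (ii) follows from Proposition 3.1, applied to the data $(0,0,J^{-1}F^T\mathfrak F(X))$. The smoothness in (iii) follows from (i) and the product estimates.

For the first term in (4.3), split $w_0$ into a smooth field and a small remainder in $B^s$, and use $\|DE\xi\|_{B^s}\lesssim\|\xi\|_{Y^{-1}}$.

For the second term, it suffices to show that $dV(X_0)\xi_j\to0$ in $B^s$ whenever $(\xi_j)$ is bounded in $Y$ and tends to zero in $Y^{-1}$. Differentiate (2.3). The volume terms contain products of $DE\xi_j$ with fixed $L^2$ functions. They tend to zero in $L^2$, because $DE\xi_j$ is bounded in $L^\infty$ and tends to zero in measure. The surface term $\partial_\xi^2W\,d\xi_j$ tends weakly to zero in $H^{1/2}(\Sigma)$. Hence $dV(X_0)\xi_j\rightharpoonup0$ in $H^1$, which embeds compactly in $B^s$. ∎

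## 5. Local existence for general data

*Proof of Theorem 1.1.* Let $(u^0,X^0)$ be data near the given ones, and write $u=V(X)+w$. Put

$$x:=m(X^0)\bigl(u^0-V(X^0)\bigr)\in\mathcal X.$$

Let $x_0$ and $w_0=m(X_0)^{-1}x_0$ correspond to the given data. By (3.14) and Lemma 4.2, System (1.4) is equivalent to

$$
\begin{aligned}
\partial_t(mw)+L_{\Phi(X)}(mw)&=mP_{\Phi(X)}f(w,X),&(mw)(0)&=x,\\
\partial_tX+\mathcal NX&=h(w,X),&X(0)&=X^0,
\end{aligned}\tag{5.1}
$$

where

$$f(w,X):=\omega w+\mathcal G(w,X)(u|_\Sigma)-Du\,a\,\bigl(u-E(u|_\Sigma)\bigr),$$

$$h(w,X):=\bigl(w+(V_2(X)-V_2(X_0))X+V_0(X)\bigr)|_\Sigma.$$

The second equation is just $\partial_tX=u|_\Sigma$. We have used it to eliminate $\partial_tX$ from $f$.

Work in the space $\bigl(C([0,T];B^s)\cap L^1(0,T;Z)\bigr)\times\mathbb E_X(T)$, with norm

$$\|(w,X)\|_\kappa:=\|w\|_{L^1(Z)}+\kappa\|X\|_{\mathbb E_X}+\kappa^2\|w\|_{C(B^s)},$$

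where $\kappa\in(0,1)$ is fixed below. Given $(w,X)$, let $\Lambda(w,X)=(\tilde w,\tilde X)$ solve the linear problems obtained by evaluating $\Phi$, $f$ and $h$ at $(w,X)$. Propositions 3.3 and 4.1 show that $\Lambda$ is well defined on a small ball of radius $r$ centred at

$$w^L:=m(X_0)^{-1}e^{-tL_{\Phi_0}}x_0,\qquad X^L:=e^{-t\mathcal N}X_0,$$

for small $T$. It is smooth in $(w,X,x,X^0)$.

Let $\epsilon$ denote any quantity that tends to zero, for fixed $\kappa$, with $r+T+\|x-x_0\|_{B^s}+\|X^0-X_0\|_Y$. On the ball,

$$\|w-w_0\|_{C(B^s)}+\|X-X_0\|_{C(Y)}+\|\partial_tX\|_{L^1(Y)}+\|X\|_{L^1(Y^1)}+\|w\|_{L^1(Z)}+\varepsilon_x(T)\le\epsilon.$$

By Lemma 4.2, $u$ is bounded in $C(B^s)$ and $\|u\|_{L^1(Z)}\le\epsilon$. We also have

$$\|u\|_{B^{s+1}(\Omega^\sharp)}^2\lesssim\|u\|_{B^s}\|u\|_Z,\qquad\|Du\,a\,(u-E(u|_\Sigma))\|_{B^s}\lesssim\|u\|^2_{B^{s+1}(\Omega^\sharp)}.\tag{5.2}$$

It follows that

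$$\|u\|_{L^2(B^{s+1}(\Omega^\sharp))}+\|f\|_{L^1(B^s)}+\|h\|_{L^1(Y)}\le\epsilon.$$

Consider a variation $(\delta w,\delta X)$, and put $\mathsf D:=\|(\delta w,\delta X)\|_1$. Lemma 4.2 and (5.2) bound $\delta u$ by $C\mathsf D$ in each of $C(B^s)$, $L^1(Z)$ and $L^2(B^{s+1}(\Omega^\sharp))$.

Every term in $\delta f$ carries a small factor, except $\mathcal G(w_0,X_0)(\delta u|_\Sigma)$. For that term, (4.3) gives

$$\|\mathcal G(w_0,X_0)(\delta u|_\Sigma)\|_{L^1(B^s)}\le C(\varepsilon+C_\varepsilon T^{1/2})\,\mathsf D$$

for every $\varepsilon>0$. Therefore

$$\|\delta(mP_\Phi f)\|_{L^1(B^s)}\le\epsilon\mathsf D,\qquad\|\delta h\|_{L^1(Y)}\le C\|\delta w\|_{L^1(Z)}+\epsilon\mathsf D.$$

Combining this with (3.10), (3.13) and (4.1), we get

$$
\begin{aligned}
\|\delta\tilde w\|_{L^1(Z)}&\le\epsilon\mathsf D,\\
\|\delta\tilde X\|_{\mathbb E_X}&\le C\|\delta w\|_{L^1(Z)}+\epsilon\mathsf D,\\
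\|\delta\tilde w\|_{C(B^s)}&\le C\|\delta X\|_{\mathbb E_X}+\epsilon\mathsf D,
\end{aligned}
$$

with $C$ independent of $\kappa$. These inequalities are triangular up to small terms, and yield

$$\|(\delta\tilde w,\delta\tilde X)\|_\kappa\le(C\kappa+3\epsilon\kappa^{-2})\|(\delta w,\delta X)\|_\kappa.$$

Fix $\kappa$ with $C\kappa\le1/4$. Then choose $r$, an upper bound for $T$, and the neighbourhood of the data, so that $\Lambda$ has Lipschitz constant at most $1/2$.

By (3.10) and (4.1), $\|\Lambda(w^L,X^L)-(w^L,X^L)\|_\kappa$ tends to zero as $T\to0$ and the data approach the given ones. After reducing $T$ and the neighbourhood, $\Lambda$ therefore maps the ball into itself. Its fixed point depends smoothly on the data, by the uniform contraction principle.

Proposition 3.3 gives $w\in\mathbb E_u(T)$, and Lemma 4.2 gives $V(X)\in\mathbb E_u(T)$, with smooth dependence in both cases. For small $r$ and $T$, the map $\Phi(X(t))$ is admissible and $X(t)$ is elliptic. This proves existence.

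Any other solution in $\mathbb E(T)$ satisfies (5.1) on a short interval. By the uniqueness in Propositions 3.3 and 4.1, it is a fixed point of $\Lambda$ there. If the interval is short enough, it also lies in the ball, so it coincides with our solution. The argument can be restarted at any time $t_1<T$, with base map $\Phi(X(t_1))$. This gives uniqueness on $[0,T]$. ∎

## 6. Global well-posedness near stable equilibria

*Proof of Theorem 1.3.* We follow the generalized principle of linearized stability [19], in discrete time. Apply Theorem 1.1 at $(0,X_*)$. In the variables $(mu,X)$, the time-$T$ map $\Theta$ is smooth on a neighbourhood of this point in $\mathcal X\times Y$. Each nearby equilibrium $X$ gives a fixed point $(0,X)$.

**First step: the linearized flow.** In (1.4), use the test field $m^{-1}\varphi$, with $\varphi$ smooth, solenoidal and zero on $\partial\Omega$. Since

$$\operatorname{Vol}'(X)(m^{-1}\varphi)=\int_\Sigma\varphi\cdot n\,d\sigma=0,$$

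we may replace $\mathcal W$ by $\mathcal W-\Pi\operatorname{Vol}$. Differentiating at $(0,X_*)$ shows that the linearized flow $\mathcal T(t)$ solves

$$\int_\Omega\partial_tu\cdot\varphi\,dy+\mathfrak a(u,\varphi)+Q(\xi,\varphi|_\Sigma)=0,\qquad\operatorname{div}u=0,\qquad\partial_t\xi=u|_\Sigma,\tag{6.1}$$

where $\mathfrak a:=\mathfrak a_{\mathrm{id}}$.

The flow $\mathcal T$ is a strongly continuous semigroup, and its trajectories depend boundedly on the data in $L^1(0,T;Z\times Y^1)$. For a bounded sequence of data, Fatou's lemma provides a time $t<T$ at which a subsequence of the trajectories is bounded in $Z\times Y^1$. That space embeds compactly in $B^s\times Y$. Hence $\mathcal T(T)=\mathcal T(T-t)\mathcal T(t)$ is compact.

**Second step: the spectrum.** Complexify the spaces. The generalized eigenspaces of $\mathcal T(T)$ for nonzero eigenvalues are finite dimensional and invariant under the semigroup. It therefore suffices to study solutions $e^{\lambda t}(u,\xi)$ of (6.1) and their Jordan chains.

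If $\lambda\ne0$, then $\xi=\lambda^{-1}u|_\Sigma$ belongs to $\ker\ell$. Testing with $\bar u$ gives

$$\operatorname{Re}\lambda\,\bigl(\|u\|_{L^2}^2+Q(\xi,\bar\xi)\bigr)+\mathfrak a(u,\bar u)=0.$$

Korn's inequality implies $\operatorname{Re}\lambda<0$, unless $(u,\xi)=0$.

If $\lambda=0$, then $u|_\Sigma=0$, and the same test gives $u=0$. The traces of solenoidal fields in $H^1_0(\Omega)$ are exactly the fields of $H^{1/2}(\Sigma)$ with zero flux. The eigenspace is thus $\{0\}\times\mathcal K$.

A Jordan chain at zero would give $\xi_0\in\mathcal K$ and a pair $(u_1,\xi_1)$ with

$$u_1|_\Sigma=\xi_0,\qquad\mathfrak a(u_1,\bar u_1)+Q(\xi_1,\bar\xi_0)=0.$$

Then $\xi_0\in\mathcal K\cap\ker\ell$. The form $Q(\cdot,\xi_0)$ vanishes on $\ker\ell$ because $\xi_0\in\mathcal K$, and on $\mathcal K$ because $\xi_0\in\ker\ell$. By normal stability, these two subspaces span the whole space. Hence $u_1=0$ and $\xi_0=0$.

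We conclude that $1$ is a semisimple eigenvalue of $d\Theta(0,X_*)=\mathcal T(T)$. Its eigenspace is tangent to a manifold of fixed points, and the rest of the spectrum lies in a disc of radius less than one.

**Last step: iteration.** Write that manifold as a graph over the eigenspace. Use coordinates $(\beta,\rho)$, where $\beta$ is the component in the eigenspace and $\rho$ is the deviation from the graph in the spectral complement. Then $\Theta(\beta,0)=(\beta,0)$.

Renorm the complement so that $\mathcal T(T)$ is a strict contraction on it. By the mean value theorem, there is $\vartheta<1$ such that, near the origin,

$$\|\rho_{j+1}\|\le\vartheta\|\rho_j\|,\qquad\|\beta_{j+1}-\beta_j\|\le C\|\rho_j\|.$$

For small $\alpha$, all iterates stay in this neighbourhood and converge geometrically to a point $(0,X_\infty)$ of the manifold. On each interval $[jT,(j+1)T]$, the Lipschitz dependence in Theorem 1.1 bounds $(u,X-X_\infty)$ in $\mathbb E$ by $C\alpha\vartheta^j$. Summing gives the decay estimate. The assertion for the Hookean law is Lemma A.2. ∎

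## Appendix A. Two geometric results

**Lemma A.1.** *Let $X_0\in Y$ be an embedding into $\Omega$. There are a smooth embedding $\iota:\Sigma\to\Omega$ and an admissible $\Phi_0$ such that $\Phi_0\circ\iota=X_0$.*

*Proof.* Choose a smooth map $\nu:\Sigma\to\mathbb R^d$ transverse to $X_0$. The trace theorem provides $\Psi\in B^{s+2}(\Sigma\times\mathbb R)$ with $\Psi(\cdot,0)=X_0$ and normal derivative $\nu$ on $\Sigma\times\{0\}$. For small $\d$, where $\d>0$ denotes the collar width, $\Psi$ is a $C^1$ embedding of $\Sigma\times[-\d,\d]$ into $\Omega$.

Take smooth maps $\Psi_j\to\Psi$ in $B^{s+2}$. For large $j$, they are embeddings of the collar whose inverses have uniformly bounded derivatives. Let $\chi\in C_c^\infty(-\d,\d)$ satisfy $\chi(0)=1$, and put

$$\Phi_0:=\mathrm{id}+\bigl(\chi\,(\Psi-\Psi_j)\bigr)\circ\Psi_j^{-1},$$

the last term being extended by zero. This term is compactly supported in $\Omega$ and tends to zero in $C^1$. Hence $\Phi_0$ is admissible for large $j$, and we take $\iota=\Psi_j(\cdot,0)$. ∎

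**Lemma A.2.** *For $W=\frac12|dX|^2$ on $\mathbb S^{d-1}$, uniformly parametrized circles and conformally parametrized round spheres are normally stable.*

*Proof.* Let $d=2$. Write $X=\sum_k\hat X_ke^{ik\theta}$, with positive orientation. Then

$$\mathcal W(X)-\operatorname{Vol}(X)=\pi\sum_k(k^2-k)|\hat X_k|^2.$$

This quadratic form is nonnegative. Its kernel consists of the maps $\hat X_0+\hat X_1e^{i\theta}$, which are equilibria with $\Pi=1$ when $\hat X_1\ne0$. Since $\ell$ does not vanish on the kernel, the kernel equals $\mathcal K$.

Let $d=3$. The maps $c+Rf$, with $c\in\mathbb R^3$, $R>0$ and $f$ an orientation-preserving Möbius transformation, form a ten-dimensional manifold of equilibria. By invariance, it suffices to consider $X_*=\mathrm{id}$, for which $\Pi=2$.

Write $\xi=\zeta+\phi n$ with $\zeta$ tangential, and split

$$\mathcal W-2\operatorname{Vol}=(\mathcal W-\operatorname{Area})+(\operatorname{Area}-2\operatorname{Vol}).$$

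The density of the first term is $\frac12(\lambda_1-\lambda_2)^2$, where $\lambda_1,\lambda_2$ are the principal stretches. The second variation of the other term is the Jacobi form of the sphere. Therefore

$$Q(\xi,\xi)=\int_{\mathbb S^2}\Bigl(2\,|(\operatorname{sym}\nabla\zeta)^\circ|^2+|\nabla\phi|^2-2\phi^2\Bigr)d\sigma,\qquad\ell(\xi)=\int_{\mathbb S^2}\phi\,d\sigma,$$

where $\circ$ denotes the trace-free part. Thus $Q\ge0$ on $\ker\ell$. The space $\mathcal K$ is spanned by the six conformal Killing fields, the three fields $\phi n$ with $\phi$ a first spherical harmonic, and $n$. This is the tangent space of the above manifold, and $\ell(n)\ne0$. ∎
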